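# Once-reinforced random walk with weak reinforcement is transient in every dimension $d\ge 3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that once-reinforced random walk on $\mathbb Z^d$ with small reinforcement is transient and converges to Brownian motion for every $d\ge3$. This settles the transient half of the conjecture of Beffara and Sidoravicius, previously known for $d\ge 6$. The proof uses the Asselah–Schapira extraction of subsets of maximal capacity to rule out folding of the path, within a renormalisation scheme in total variation.

## 1. Introduction

Once-reinforced random walk (ORRW), introduced by Davis [D], crosses an incident edge with probability proportional to $1+a$ if it has crossed that edge before, and to $1$ otherwise. Beffara and Sidoravicius conjectured that on $\mathbb Z^d$, $d\ge3$, it is transient for small $a$ and recurrent for large $a$; see [K, EK].

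**Previous results.** Elboim and Kozma [EK] proved transience and an invariance principle for small $a$ when $d\ge6$. Transience for small $a$ is also known on non-amenable graphs [CT], and a phase transition is known on certain trees [KS]. On $\mathbb Z^d$, Bou-Rabee and Peres [BP] proved that the range has order at least $n^{d/(d+1)}$, improving on [CT]. They record (October 2026) that for $2\le d\le5$ no value $a>0$ is known to give either recurrence or transience.

**The new result.** We treat a larger class of walks. Let $E=\{\pm e_1,\dots,\pm e_d\}$. A *symmetric rule* is a family of probability vectors $q(\cdot\mid P)$ on $E$, indexed by $P\subset E$, with $q(ge\mid gP)=q(e\mid P)$ for every signed permutation $g$ of the coordinates. The associated walk $W$ starts at $0$ and takes the step $e$ with probability $q(e\mid P)$, where $P$ is the set of directions of the previously crossed edges at its current site. ORRW is the case $q(e\mid P)=(1+a1_{e\in P})/(2d+a|P|)$.

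**Theorem 1.** *For every $d\ge3$ there is $\varepsilon_0>0$ such that the following holds for every symmetric rule with $\max_{e,P}|q(e\mid P)-\frac1{2d}|\le\varepsilon_0$.*

1. *The walk is transient. In fact, for every $p>1/(d-2)$, almost surely $|W_n|\ge\sqrt n\,(\log n)^{-p}$ for all large $n$.*
2. *There is $\sigma>0$ such that $(W_{\lfloor n\tau\rfloor}/\sqrt n)_{\tau\ge0}$ converges in law to Brownian motion with covariance $(\sigma^2/d)I$.*

*In particular, both statements hold for ORRW on $\mathbb Z^d$, $d\ge3$, when $|a|$ is small.*

For ORRW with $a>0$, the cases $d=3,4,5$ are new. We do not address recurrence for large $a$.

**Method and credit.** The proof in [EK] uses times after which the walk avoids its past. In $d=3$ the future meets the past at every scale. We show instead that these meetings have little effect in law. There are three parts.

* **Locality (Section 3).** Two walks with different pasts can be coupled to leave the same trace, except near the places where the pasts differ. The coupling error contracts from one scale to the next if the drift is small.
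* **Drift (Sections 3 and 4).** The drift caused by the past is a sum of odd local contributions. These cancel, because the walk itself produced the past.
* **No folding (Section 5).** Both steps need bounds on the time spent in balls. We show that one overfull cell forces many well-filled cells. Following Asselah and Schapira [AS], we extract from these a subfamily whose capacity is proportional to its size. This forces the next scale to be overfull as well.

From [AS] we also take the idea of transferring deviations of a sum along the path to its conditional means over long blocks. From [EK] we take the adversary acting outside a box, the supermartingale that makes distant boxes effectively independent, and the volume exhaustion argument. Propagating a total variation estimate together with a sharper weak estimate is an idea of Bolthausen and Zeitouni [BZ]. Cancellation of drift by symmetry is central to the work on random environments in [BK, SZ]. The proof below uses only standard facts about martingales, potential theory and simple random walk.

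## 2. Conventions

We work with the lazy walk $X$, which stays put with probability $1/2$ and otherwise follows the rule.

An *environment* is a finite set $A$ of edges. Its *pattern* $A(y)\subset E$ at $y$ is the set of directions of its edges at $y$, and $\operatorname{supp}A=\{y:A(y)\ne\varnothing\}$. A *state* is a pair $\omega=(A,x)$, with *position* $x$. Adding each crossed edge to the environment gives a Markov chain $\omega_n=(A_n,X_n)$, with law $P_\omega$. The *fresh* state is $o_x=(\varnothing,x)$, and $o=o_0$. We write $\mathcal D(\omega,\omega')$ for the set of sites where the patterns of two states differ.

Balls $B(x,\rho)$ are closed and Euclidean, and $K^{+\rho}$ is the closed $\rho$-neighbourhood of $K$. We put $d_Y(x)=\operatorname{dist}(x,Y)$ and $\ell_n(K)=\#\{i\le n:X_i\in K\}$. Total variation distance is $\|\cdot\|$.

Let $S$ be lazy simple random walk and $p_u$ its $u$-step law. We use the following standard bounds [LL]:

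* $p_u(x)\le Cu^{-d/2}e^{-c|x|^2/u}$, and first differences of $p_u$ are at most $Cu^{-(d+1)/2}$;
* differences of order $i\le3$ have $\ell^1$ norm at most $Cu^{-i/2}$, and hence $\|p_{u+1}-p_u\|\le C/u$.

A *$\Lambda$-admissible walk* starts from a fresh state and follows the lazy rule whenever it is in $\Lambda$. Outside $\Lambda$ it stays put or moves to a neighbour with arbitrary history-dependent probabilities. Given its past $\mathcal F_n$, it has law $P_{\omega_n}$ until it leaves $\Lambda$.

**Lemma 2.** *From any state, the expected exit time from $B(z,\rho)$, $\rho\ge1$, is at most $C\rho^{d+1}$.*

*Proof.* At a site with pattern $E$ the rule is uniform by symmetry, so $|X-z|^2$ has mean increment $1/2$. At any other site of the ball the mean increment is at least $1/2-\rho$, and a new edge is crossed with probability at least $1/(8d)$. The expected number of steps of the second kind is therefore at most $C\rho^d$. Apply optional stopping. ∎

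**Exponents and time scales.** Fix
$$\gamma=10^{-4},\qquad\delta=\gamma^2/1000,\qquad\eta=\delta/(100d),\qquad 0<\kappa\ll\eta,\qquad\nu=20\kappa .$$
Put $t_0=2$, $J_j=\lceil t_j^\eta\rceil$ and $t_{j+1}=J_jt_j$. When $t=t_j$, always assumed large, we write
$$J=J_j,\quad T=Jt,\quad r=t^{1/2+\kappa},\quad\xi(t)=t^{1/2-\eta/20},\quad D_k=t^{\kappa/2}(\sqrt{kt}+r).$$
The interval $[it,(i+1)t]$ is *block* $i$, and $\omega[i]=(A[i],X[i])$ stands for $\omega_{it}$.

The notation $f\lesssim g$ means $f\le t^{C\kappa}g$, with $C$ depending only on $d$. We take $\kappa$ so small that the finitely many such factors below are at most $J^{1/1000}$.

## 3. One renormalisation step

**Definition 3.** Let $t=t_j$, let $t^{-1/10}\le\varepsilon\le t^{-\delta}$, and let $u\in[t/2,2t]$ be an integer. A set $\mathcal G$ of states, invariant under translations and under $y\mapsto-y$, is *$(t,\varepsilon,u)$-good* if the following hold for all $\omega,\omega'\in\mathcal G$ with the same position $x$.

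* **(G1)** $P_\omega(\max_{n\le t}|X_n-x|>r)\le t^{-10}$.
* **(G2)** The law of $X_t-x$ under $P_\omega$ is within $J^2\varepsilon$ of $p_u$.
* **(G3)** $|E_\omega(X_t-x)|\le\varepsilon\sqrt t/J$.
* **(G4)** $P_\omega$ and $P_{\omega'}$ can be coupled so that, with probability at least $1-\varepsilon$, both $X_t=X'_t$ and $\mathcal D(\omega_t,\omega'_t)\subset\mathcal D(\omega,\omega')^{+\xi(t)}$.

Note that $\varepsilon\le J^{-99d}$. In Sections 3 and 4, $\mathcal G$ is $(t,\varepsilon,u)$-good with $2/3\le u/t\le3/2$. Put
$$\beta_k(\omega)=P_\omega(\omega_n\notin\mathcal G\text{ for some }n\le kt).$$
The Markov property gives $E_\omega\beta_{k-i}(\omega[i])\le\beta_k(\omega)$.

**Lemma 4.** *Let $1\le k\le\varepsilon^{-1/4}$, and let $\omega,\omega'$ be any states with position $x$.*

*(a) We can couple $X$ with $S$, started at $x$, so that with probability at least $1-kJ^2\varepsilon$ the following holds: $X[i]=S_{iu}$ for every $i\le k$ such that $\omega[0],\dots,\omega[i-1]\in\mathcal G$.*

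*(b) The probability that, for some $n\le kt$, both $|X_n-x|>D_k$ and $\omega_0,\dots,\omega_{n-1}\in\mathcal G$ is at most $\exp(-t^{\kappa/3})$.*

*(c) There is a coupling with $X[k]=X'[k]$ and $\mathcal D(\omega[k],\omega'[k])\subset\mathcal D(\omega,\omega')^{+r}$, except with probability $2k\varepsilon+\beta_k(\omega)+\beta_k(\omega')$.*

*(d) Let $\Gamma\subset\mathbb Z^d$, let $A^0$ be an environment, and let $1\le m\le k$. Let $\Phi$ be a $[0,1]$-valued function of the position and of the patterns outside $\Gamma^{+r}$. There is $F:\mathbb Z^d\to[0,1]$ such that*
$$|E_\omega\Phi(\omega[k])-p_{mu}*F(x)|\le C\big(kJ^2\varepsilon+\beta_k(\omega)\big)$$
*for all $\omega=(A,x)$ such that $A$ agrees with $A^0$ outside $\Gamma$ and $B(x,D_m)\subset\Gamma$.*

*Proof.* (a) Apply (G2) block by block.

(b) By (a), (G1) and Kolmogorov's inequality, the probability of moving a distance $C(\sqrt{kt}+r)$ within $kt$ steps through states of $\mathcal G$ is at most $1/2$, from any state. The event in question requires $ct^{\kappa/2}$ successive moves of this kind.

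(c) Write $\mathcal D_i=\mathcal D(\omega[i],\omega'[i])$. We couple block by block, keeping $X[i]=X'[i]$. If $\operatorname{dist}(X[i],\mathcal D_i)>r$, the walks take the same steps as long as they stay in $B(X[i],r)$. Otherwise we use (G4), and say that block $i$ *fails* if the event in (G4) does not occur.

We stop at the first failure or *accident*, and then continue independently. The accidents are:

1. $\omega[i]$ or $\omega'[i]$ is not in $\mathcal G$;
2. for some $i_0\le i$, more than $t^{\eta/30}$ of the points $X[i_0],\dots,X[i]$ lie in $B(X[i_0],4r)$;
3. block $i$ does not fail, but one of the walks leaves $B(X[i],r)$ during it.

The first two are checked at each time $it$, $i\le k$.

From any state, consider the number of $i\le k$ such that $\omega[0],\dots,\omega[i]\in\mathcal G$ and $X[i]$ lies in a given ball of radius $4r$. By (a) and $d\ge3$, its mean is at most $Ct^{d\kappa}$. By the Markov property it has an exponential tail on that scale. Together with (G1), this gives
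$$P(\text{the coupling is stopped by an accident})\le\beta_k(\omega)+\beta_k(\omega')+t^{-9}.\tag{1}$$

It remains to show that $\mathcal D_i\subset\mathcal D_0^{+r}$ as long as we have not stopped. A site that first enters the disagreement set during block $i'$ lies in $B(X[i'],r)$ and within $\xi(t)$ of a site of $\mathcal D_{i'}$. Suppose $y\in\mathcal D_i\setminus\mathcal D_0^{+r}$, and trace these sites backwards from $y$. We find at least $r/\xi(t)-1>t^{\eta/30}$ distinct indices $i'$ with $X[i']\in B(y,2r)$. This is an accident of the second kind.

(d) For each $y$, consider the states with position $y$ that agree with $A^0$ outside $\Gamma$. Choose one whose $\beta_{k-m}$ is within $\varepsilon$ of the infimum, and let $F(y)$ be the mean of $\Phi(\omega[k-m])$ from it. By (c), every such state $\tilde\omega$ satisfies
$$|E_{\tilde\omega}\Phi(\omega[k-m])-F(y)|\le3k\varepsilon+2\beta_{k-m}(\tilde\omega).$$
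By (b), $\omega[m]$ agrees with $A^0$ outside $\Gamma$ except with probability $\varepsilon+\beta_k(\omega)$. Apply the last display to $\omega[m]$, and then use (a). ∎

Call $(A,x)$ *sparse* if
$$\big|(\operatorname{supp}A)^{+10r}\cap B(x,20\sqrt k\,r)\big|\le t^{30d\kappa}\,k\,t^{d/2}\qquad(1\le k\le J).$$
Let $\mathcal G^+\subset\mathcal G$ be the set of sparse states with $\beta_J\le t^{-20}$. If $(A,x)$ is sparse and $\omega'\in\mathcal G^+$ has position $x$, then Lemma 4(a) and $d\ge3$ give
$$P_{\omega'}\big(X[k]\in(\operatorname{supp}A)^{+10r}\big)\lesssim(1+k)^{-1/2}\qquad(0\le k\le J).\tag{2}$$
The same bound holds for $S_{ku}$ started at $x$.

**Proposition 5.** *Suppose $o\in\mathcal G^+$, and put $\varepsilon'=\varepsilon J^{-1/10}$. There is an integer $u'$ with $|u'/T-u/t|\le t^{-\delta/2}$ such that $\mathcal G^+$ satisfies (G1), (G2) and (G4) with parameters $(T,\varepsilon',u')$.*

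*Proof.* (G1) follows from Lemma 4(b).

*(G2).* Let $\mu$ be the law of $X_t$ under $P_o$. By symmetry it is centred and has scalar covariance. By (G4), for $\omega\in\mathcal G^+$ the law of $X_T-x$ is within $2J\varepsilon$ of $\mu^{*J}$.

Let $v$ be the integer nearest to $2E_o|X_t|^2$. By (G1) and (G2), $|v-u|\lesssim J^2\varepsilon t$. So the signed measure $\pi=\mu-p_v$ has norm $\lesssim J^2\varepsilon$. Its mass and mean are zero, its second moments are $O(1)$, and its third absolute moment is $\lesssim t^{3/2}J^2\varepsilon$.

Expand $(p_v+\pi)^{*J}$ and apply Taylor's formula to the term linear in $\pi$:
$$\|\mu^{*J}-p_{Jv}\|\le J\|\pi*p_{(J-1)v}\|+CJ^2\|\pi\|^2\lesssim t^{-1}+J^{3/2}\varepsilon+J^6\varepsilon^2 .$$
This proves (G2) with $u'=Jv$.

*(G4).* Let $\omega,\omega'\in\mathcal G^+$ have the same position, and put $\mathcal D=\mathcal D(\omega,\omega')$. Let $\Phi$ be a $[0,1]$-valued function of the position and of the patterns outside $\mathcal D^{+\xi(T)}$. It suffices to show that its means at time $T$ differ by at most $\varepsilon'$.

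Run the coupling of Lemma 4(c) for $J$ blocks. Let $F_i(\tilde\omega)=E_{\tilde\omega}\Phi(\omega[J-i])$, and let $\mathcal E_i$ be the event that the coupling is stopped by a failure of block $i$. By (1),
$$E_\omega\Phi(\omega_T)-E_{\omega'}\Phi(\omega'_T)=\sum_{i<J}E\big[F_{i+1}(\omega[i+1])-F_{i+1}(\omega'[i+1]);\,\mathcal E_i\big]+O(t^{-9}).\tag{3}$$

Condition on the history up to time $it$, and suppose that the coupling has not stopped. Failure has conditional probability at most $\varepsilon$, and is possible only if $X[i]\in\mathcal D^{+2r}$. Since $\mathcal D\subset\operatorname{supp}A\cup\operatorname{supp}A'$, the latter event has probability $\lesssim(1+i)^{-1/2}$ by (2).

Put $m=m_i=\min(\lceil J^{3/4}\rceil,J-i-1)$. If $m=0$, bound the conditional expectation in (3) by $\varepsilon$. Otherwise apply Lemma 4(d) with $A^0=A[i]$ and $\Gamma=\mathcal D^{+(3r+D_m)}$. This is allowed because $4r+D_m\lesssim J^{3/8}\sqrt t$, while $\xi(T)\ge J^{2/5}\sqrt t$.

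We obtain a single function $\widehat F=p_{mu}*F$ of the position. It approximates $F_{i+1}$ at both $\omega[i+1]$ and $\omega'[i+1]$, with error $C(J^3\varepsilon+\beta_{J-i-1})$, unless a walk leaves $B(X[i],r)$ in block $i$. The error is paid only on $\mathcal E_i$. So replacing $F_{i+1}$ by $\widehat F$ changes the $i$-th term of (3) by $O(J^3\varepsilon^2+t^{-9})$.

Now
$$\widehat F(X[i]+z)=\widehat F(X[i])+g\cdot z+O(|z|^2/(mt)),\qquad |g|\le C/\sqrt{mt}.$$
The two endpoints coincide when the block does not fail. The contribution of the linear term on the failure event therefore equals its full expectation, which is at most $C\varepsilon/(J\sqrt m)$ by (G3). By (G1), the quadratic term contributes $\lesssim\varepsilon/m$. Hence the absolute value of (3) is
$$\lesssim J^4\varepsilon^2+\varepsilon\sum_{i<J}\frac{(1+i)^{-1/2}}{1+m_i}\lesssim\varepsilon J^{-1/4},$$
and so it is at most $\varepsilon'$. ∎

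Let $\mathcal G'$ be the set of states in $\mathcal G^+$ that satisfy (G3) with parameters $(T,\varepsilon')$. If $o\in\mathcal G^+$, then $\mathcal G'$ is $(T,\varepsilon',u')$-good. The next formula will show that the states met by the walk belong to $\mathcal G'$.

**Proposition 6.** *Suppose $o\in\mathcal G^+$. Put $\alpha=\varepsilon\sqrt t/J$ and $m=\lceil\sqrt J\rceil$. There is a function $\varphi$ from environments to $\mathbb R^d$, depending only on the patterns in $B(0,3r)$, with $|\varphi|\le2$ and $\varphi(-A)=-\varphi(A)$, such that for all $\omega=(A,x)\in\mathcal G^+$,*
$$\Big|\alpha^{-1}E_\omega(X_T-x)-\sum_{k=m}^{J-m-1}\sum_yp_{ku}(y-x)\,\varphi(A-y)\Big|\lesssim J^{1/4}.$$

*Proof.* Let $h(\omega)=\alpha^{-1}E_\omega[X_t-x;\ \max_{n\le t}|X_n-x|\le r]$ if this vector has norm at most $2$, and $h(\omega)=0$ otherwise. The function $h$ is odd, translation invariant, and determined by the patterns in $B(x,r)$. By (G1) and (G3),
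$$\alpha^{-1}E_\omega(X_T-x)=\sum_{k<J}E_\omega h(\omega[k])+o(1).$$

Let $\chi$ be the uniform distribution on the lattice points of $B(0,r)$, and put $h_y(\omega)=h(\omega)\chi(x-y)$. Then $h=\sum_yh_y$, and $h_y$ depends only on the position and the patterns in $B(y,2r)$. Put
$$a_k(y)=E_\omega h_y(\omega[k]),\qquad a^0_k(y)=E_{o_x}h_y(\omega[k]),\qquad U=(\operatorname{supp}A)^{+4r}.$$
By symmetry, $\sum_ya^0_k(y)=0$. When the coupling of Lemma 4(c) between $\omega$ and $o_x$ succeeds, the values of $h_y$ agree for all $y\notin U$. Hence
$$E_\omega h(\omega[k])=\sum_{y\in U}\big(a_k(y)-a_k^0(y)\big)+O(J\varepsilon).\tag{4}$$
By (2), the terms with $k<2m$ contribute $\lesssim J^{1/4}$ in total. For $k\ge2m$, Lemma 4(a) lets us replace $U$ by $U_k=U\cap B(x,20\sqrt k\,r)$ at a cost $O(J^3\varepsilon)$. By sparseness, $|U_k|\lesssim kt^{d/2}$.

*Definition of $\varphi$.* Given $z$ and the patterns of an environment $\tilde A$ in $B(0,3r)$, choose a state with this position and these patterns whose $\beta_m$ is within $\varepsilon$ of the infimum. Let $f^0(\tilde A,z)$ be the mean of $h_0(\omega[m])$ from that state. By Lemma 4(c), every state $\tilde\omega=(\tilde A,z)$ satisfies
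$$|E_{\tilde\omega}h_0(\omega[m])-f^0(\tilde A,z)|\le Cr^{-d}\big(J^3\varepsilon+\beta_m(\tilde\omega)\big).\tag{5}$$
By symmetry, (5) also holds for $\frac12[f^0(\tilde A,z)-f^0(-\tilde A,-z)]$. Let $f(\tilde A,z)$ be the projection of this vector onto the centred ball of radius $2p_{mu}*\chi(z)$. By Lemma 4(a), $E_{\tilde\omega}h_0(\omega[m])$ lies in that ball up to an error of the size in (5). So (5) holds for $f$ too. Set $\varphi(\tilde A)=\sum_zf(\tilde A,z)$. This function is odd, so $\varphi(\varnothing)=0$, and $|\varphi|\le2$.

*Evaluation of (4).* Let $k\ge2m$ and $n=k-m$. By the Markov property and (5),
$$a_k(y)=E_\omega f(A[n]-y,X[n]-y)+O(r^{-d}J^3\varepsilon).$$
Errors of this size sum to $o(1)$ over $y\in U_k$ and $k<J$, and we omit them from now on.

Replacing $A[n]$ by $A$ matters only if the walk visits $B(y,3r)$ during the first $n$ blocks. By (G1), Lemma 4(a) and the bound on $f$, the error is at most
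$$C\sum_{i<n}P\big(S_{iu}\in B(y,4r)\big)\,((k-i)t)^{-d/2}.$$
By (2), its sum over $y\in U$ and $k$ is
$$\lesssim\sum_{k<J}\sum_{i<k-m}(1+i)^{-1/2}(k-i)^{-3/2}\le C\sqrt{J/m}\le CJ^{1/4}.$$

By Lemma 4(a), what remains is $\sum_zp_{nu}(y+z-x)f(A-y,z)$. Replace $p_{nu}(y+z-x)$ by $p_{nu}(y-x)$. This costs $\lesssim\sqrt{mt}\,(kt)^{-(d+1)/2}$ for each $y$, hence $\lesssim\sqrt m/k$ for each $k$, and $\lesssim J^{1/4}$ in total.

We are left with $p_{nu}(y-x)\varphi(A-y)$. This vanishes off $U$, and its sum over $U\setminus U_k$ is negligible. The same computation applies to $a_k^0(y)$, with main term $p_{nu}(y-x)\varphi(\varnothing)=0$. ∎

## 4. Concentration along the past

In this section $X$ is any $\Lambda$-admissible walk. An event holds *with overwhelming probability* (w.o.p.) if its probability is at least $1-\exp(-t^{\kappa/4})$.

We use the following decomposition. Let $1\le l\le J$ and $1\le I\le t$, and let $K$ satisfy $K^{+D_l}\subset\Lambda$. Let $\tau_1$ be the first time in $K$, and let $\tau_{i+1}$ be the first time in $K$ at or after $\tau_i+lt$. The intervals $[\tau_i,\tau_i+lt]$ are the *runs*. They contain all visits to $K$.

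A run is *slow* if the walk stays within $D_l$ of the run's starting point, and in each of its $l$ blocks stays within $D_1$ of that block's starting point. Apply Lemma 4(b) to the first $\lfloor I\rfloor+1$ runs and their blocks. Except with probability $t^2\exp(-t^{\kappa/3})$, we get:

> **(R)** Suppose that $\ell_n(K^{+D_l})\le Ilt$, and that $\omega_i\in\mathcal G$ for all $i\le n$ with $X_i\in K^{+D_l}$. Then all runs are slow up to time $n$, and at most $I$ runs are complete by then.

**Lemma 7.** *Suppose $o\in\mathcal G^+$. Fix $x$, put $B_k=B(x,t^{3\kappa}\sqrt{kt})$, and suppose $B_J\subset\Lambda$. W.o.p., the following hold at every time $n$ such that $X_n=x$ and $\ell_n(B_k)\le t^{1+66\kappa}k$ for $1\le k\le J$.*

*(i) If $\omega_i\in\mathcal G$ for all $i\le n$ with $X_i\in B_J$, then $\omega_n$ is sparse.*

*(ii) If $\omega_i\in\mathcal G^+$ for all such $i$, then $\omega_n\in\mathcal G'$.*

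*Proof.* Fix $k$, and take $K=B(x,30\sqrt k\,r)$ and $I=t^{66\kappa}k/l$. For $l\le k$ we have $K^{+D_l}\subset B_k$.

(i) Take $l=1$. By (R), the set $K\cap\operatorname{supp}A_n$ is covered by $I+1$ balls of radius $D_1$. This gives the bound in the definition of sparseness.

(ii) Take $l=\lceil\sqrt k\rceil$, and put
$$w(y)=(kt)^{d/2}p_{ku}(y-x)1_{|y-x|\le\sqrt k\,r},\qquad Z_n=\sum_yw(y)\varphi(A_n-y).$$
Then $|w|\le C$ and $|w(y)-w(z)|\le C|y-z|/\sqrt{kt}$. Also $Z_0=0$, and $Z$ changes only during runs. We claim that w.o.p.
$$|Z_n|\lesssim k^{3/4}t^{d/2}\tag{6}$$
at all the times in question.

For a run starting from $\omega=(A,z)\in\mathcal G^+$, let
$$\Psi=1_{\{\text{the run is slow}\}}\sum_y\big[\varphi(A[l]-y)-\varphi(A-y)\big].$$
Only sites $y$ within $3r$ of the path contribute, so $|\Psi|\lesssim lt^{d/2}$. For the walk started from $o_z$, the mean of $\Psi$ is zero by symmetry.

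Couple the walks from $\omega$ and $o_z$ by Lemma 4(c). With probability $1-O(l\varepsilon)$ the coupling succeeds, both runs are slow, and no block moves farther than $r$. On this event the terms with $y\notin(\operatorname{supp}A)^{+4r}$ agree. The other terms contribute at most $Cr^d$ for each block of either walk that starts in $(\operatorname{supp}A)^{+8r}$. By (2),
$$|E_\omega\Psi|\lesssim\sqrt l\;t^{d/2}.$$

Over a slow run, $Z$ changes by $w(z)\Psi$ up to an error $\lesssim lt^{d/2}\sqrt{l/k}$. Set $\Psi=0$ for runs that never start or that start outside $\mathcal G^+$. Subtract the conditional means, and apply the maximal Azuma inequality to the first $I$ runs. With (R), this gives w.o.p.
$$t^{-d/2}|Z_n|\lesssim l\sqrt I+I\sqrt l+Il\sqrt{l/k}+l\lesssim k^{3/4}.$$
The four terms account for the martingale, the conditional means, the variation of $w$, and a last incomplete run. This proves (6).

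Since $d\ge3$, Proposition 6 and (6) give
$$|E_{\omega_n}(X_T-x)|\lesssim\alpha\Big(J^{1/4}+\sum_{k\le J}k^{-3/4}\Big)\lesssim\alpha J^{1/4}.$$
The bound required for membership of $\mathcal G'$ is $\varepsilon'\sqrt T/\lceil T^\eta\rceil\ge\alpha J^{1/3}$. ∎

The next lemma says that smoothed occupation measure is nearly harmonic wherever the states are good.

**Lemma 8.** *Let $tJ^2\le\rho^2\le tJ^4$, and let $\Sigma\subset\mathbb R^d$ satisfy $\Sigma^{+2\rho}\subset\Lambda$. Let $f$ be smooth and locally constant outside $\Sigma^{+\rho}$, with $|\nabla^if|\le C\rho^{-i}$ for $0\le i\le3$. W.o.p.,*
$$\Big|\sum_{i\le n}\Delta f(X_i)\Big|\le\rho^{1.9\nu}$$
*at every time $n$ such that $\ell_n(\Sigma^{+2\rho})\le\rho^{2+3.1\nu}$ and $\omega_i\in\mathcal G$ for all $i\le n$ with $X_i\in\Sigma^{+2\rho}$.*

*Proof.* Use (R) with $K=\Sigma^{+(\rho+1)}$, $l=1$ and $I=\rho^{2+3.1\nu}/t$. Consider a run starting at $z$ from a state of $\mathcal G$. The increment of $f(X)$ over the run, multiplied by the indicator that the run is slow, is bounded by $CD_1/\rho$. By (G1), (G2) and Taylor's formula, its conditional mean is
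$$\frac u{4d}\Delta f(z)+O\big(t^{3/2}\rho^{-3}+J^2\varepsilon D_1/\rho\big).$$
These errors sum to $o(1)$ over $I$ runs. By Azuma's inequality, the martingale part is w.o.p. at most $Ct^\kappa\sqrt I\,D_1/\rho\le\rho^{1.85\nu}$.

Since $f(X)$ does not change between runs, its increments over the complete runs sum to $O(1)$. Thus $t\sum\Delta f(X_{\tau_i})=O(\rho^{1.85\nu})$, where the sum is over complete runs. This differs from $\sum_{i\le n}\Delta f(X_i)$ by $O(ItD_1\rho^{-3}+t\rho^{-2})=o(1)$. ∎

## 5. Folding propagates to the next scale

This section is deterministic. Let $G$ denote the Newtonian potential on $\mathbb R^d$. We begin with the extraction lemma of [AS, Lemma 3.2], in the form we need.

**Lemma 9.** *Fix $c_1\in(0,1)$. From any $k$ balls of radius $c_1$ with $1$-separated centres, one can select at least $ck^{1-2/d}\ge ck^{1/3}$ balls such that the sum $\pi$ of their uniform probability measures satisfies $G\pi\le C$. The constants depend only on $d$ and $c_1$.*

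*Proof.* Put $D=k^{2/d^2}$. A maximal $D$-separated set of centres has at least $ck/D^d=ck^{1-2/d}$ points. Discard points if necessary so that their number $n$ is at most $k^{1-2/d}$. Then $G\pi\le C+CD^{2-d}n^{2/d}\le C$. ∎

Fix a smooth radial function $\psi$ with $1_{B(0,1/2)}\le\psi\le1_{B(0,1)}$.

**Lemma 10.** *For $M,h\ge1$ there is an integer $C_*(M,h)\ge h$ with the following property. Let $H\ge1$, let $L$ be large in terms of $M,h,H$, and let $\varepsilon_1$ be small in terms of all of these.*

*Let $\mu$ be a finite measure on $\mathbb R^d$, put $N=\psi*\mu$, let $|Y|\le M$, and put*
$$\Omega=\{x\in B(0,4HL):N(x)<1,\ d_Y(x)>h\}.$$
*Let $x_0\in B(0,HL)$ satisfy $N(x_0)\ge1$ and $d_Y(x_0)\ge C_*$. Assume that $|\Delta N|\le\varepsilon_1$ on $\Omega$. Assume also that $|\int_{B(x_0,i)}\Delta N|\le\varepsilon_1$ for every integer $1\le i\le L$ with $\partial B(x_0,i)\subset\Omega$. Then*
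$$\mu(B(0,L/2))\ge L^{9/4}.$$

*Proof.* Here $o(1)$ refers to $\varepsilon_1\to0$. Let $D$ be the interior of $B(0,4HL)$, and put
$$P=\sum_{y\in Y}\min\Big(1,\frac{h^{d-2}}{|x-y|^{d-2}}\Big),\qquad U=\min(1,N+P),\qquad V=U+\frac{\varepsilon_1}{2d}\big((4HL)^2-|x|^2\big).$$
A point of $D$ where $U<1$ lies in $\Omega$, and near it $V$ is smooth with $\Delta V\le0$. A point where $U=1$ is a maximum of $U$. So $V$ has the local super-mean-value property everywhere in $D$. Thus $V$ is nonnegative and superharmonic in $D$, and $V=U+o(1)$. Let $\sigma=-\Delta V$ be its Riesz measure.

There is $c_1=c_1(M,d)>0$ such that
$$\text{every }B(x,3)\text{ contains a ball of radius }c_1\text{ on which }U\ge U(x)-\tfrac1{10}.\tag{7}$$
Indeed, if $\mu(B(x,2))$ exceeds a large constant, then some ball of radius $1/4$ centred in $B(x,2)$ has mass at least $1$, and $N\ge1$ on that ball. Otherwise $U$ has bounded Lipschitz constant on $B(x,1)$.

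Put $B_i=B(x_0,i)$ and $m_i=\max_{\partial B_i}U$ for $i\le L$. Suppose $m_i<1$. Then $\partial B_i\subset\Omega$, and computing the flux of $V$ through this sphere gives
$$\sigma(B_i)\le Ch^{d-2}|Y\cap B_i|+o(1).\tag{8}$$
By the maximum principle, $V\le m_i+o(1)+G(\sigma|_{B_i})$ in $B_i$. Suppose that $U\ge m_i+\frac1{10}$ on $k$ balls of radius $c_1$ inside $B_i$, with $1$-separated centres. Integrate the last inequality against the measure $\pi$ of Lemma 9, and use $G\pi\le C$. This gives
$$\sigma(B_i)\ge ck^{1/3}.\tag{9}$$

For $4\le i<C_*$, the ball $B_i$ contains no point of $Y$. By (7) it contains a small ball on which $U\ge0.9$. So (8) and (9) force $m_i>0.8$. Apply (7) on the spheres with $i=10,20,\dots$. We obtain at least $C_*/20$ separated small balls inside $B_{C_*}$ on which $U\ge0.7$.

Choose $C_*$ so large that the right side of (9) with $k=C_*/20$ exceeds $CMh^{d-2}+1$. Then (8) and (9) force $m_i>0.6$ for $C_*\le i\le L$. By (7) again, $V\ge1/2$ on at least $L/20$ separated small balls in $B(0,3HL)$.

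Apply Lemma 9 to these balls. Let $G_D$ be the Green function of $D$. Since $G_D\pi\le C$, the minimum principle gives $V\ge cG_D\pi$ in $D$. As $G_D\ge c(H)L^{2-d}$ on $B(0,3HL)\times B(0,3HL)$, we get $V\ge cL^{1/3+2-d}$ on $B(0,L/4)$. Finally,
$$C\mu(B(0,L/2))\ge\int_{B(0,L/4)}N\ge\int_{B(0,L/4)}(U-P)\ge cL^{7/3}-CL^2,$$
with constants independent of $L$. ∎

## 6. The induction

Fix the constants
$$n_0=\Big\lceil\frac{\log(40d)}{\log(1+\eta)}\Big\rceil,\qquad b_0=50(n_0+2),\qquad b=M=40d(d+b_0+2),$$
$$C_1=C_*(M,11),\qquad H=20MC_1,\qquad C_2=\max\big(C_1,C_*(M,14H+1)\big).$$
Then fix an integer $L\ge C_2$ with $L^{1/4-2\nu}>4$, large enough for Lemma 10 with $h=11$ and with $h=14H+1$. All of these depend only on $d$.

A *scale* is a large power $\rho$ of $L$. Let $j(\rho)$ be the largest $j$ with $t_{j+2}\le\rho^2$. For $t=t_{j(\rho)}$ we have $tJ^2\le\rho^2\le tJ^4$. Also $j(L\rho)\le j(\rho)+1$. Put
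$$N_n(x,\rho)=\sum_{i\le n}\psi\Big(\frac{X_i-x}\rho\Big),\qquad\lambda_\rho=\rho^{2+2\nu},\qquad\Lambda_\rho(x)=B(x,6H\rho).$$

A *cell* is a pair $(x,\rho)$ with $x\in\mathbb Z^d$. It is *light* at time $n$ if $N_n(x,\rho)\le\lambda_\rho$. Given a class $\mathcal G$, the cell is *tame* at time $n$ if:

* **(T1)** $\ell_n(B(y,\rho'))\le\rho^{3\nu}\rho'^2$ for all lattice points $y\in B(x,4\rho)$ and all $\sqrt\rho\le\rho'\le\rho$;
* **(T2)** $\omega_i\in\mathcal G$ for all $i\le n$ with $X_i\in B(x,4\rho)$.

The cell is *spoiled* if at some time it is light but not tame. The induction hypothesis is the following.

> **$\mathbf H(s)$.** For $t=t_{j(s)}$ there is a $(t,t^{-\delta},u)$-good class such that, for every $\Lambda_s(0)$-admissible walk, the cell $(0,s)$ is spoiled with probability at most $s^{-b}$.

We call $u/t$ the *diffusivity* of a good class.

**Proposition 11.** *Let $s$ be a sufficiently large scale and put $R=s^{20d}$. Suppose $\mathbf H(s)$ holds with diffusivity in $[3/4,5/4]$. Then:*

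*(i) $\mathbf H(R)$ holds.*

*(ii) For each scale $s\le\rho<R$ there is a good class at time scale $t_{j(\rho)}$ for which $P_o((0,\rho)\text{ is spoiled})\le R^{-50}$.*

*The diffusivities of all these classes are within $s^{-\delta/3}$ of the given one.*

The proof takes the rest of this section.

### Set-up

Let $\mathcal G_{j(s)}$ be the given class. For $j(s)\le j<j(R)$, put $\mathcal G_{j+1}=(\mathcal G_j)'$ if $o\in\mathcal G_j^+$. Otherwise let $\mathcal G_{j+1}$ be empty, with unchanged diffusivity. By Proposition 5, each $\mathcal G_j$ is good at time scale $t_j$, with
$$\varepsilon=t_{j(s)}^{-\delta}\,(t_j/t_{j(s)})^{-1/10}.$$
Since $j(R)-j(s)\le n_0$, the diffusivities change by at most $s^{-\delta/3}$ in total. For $s\le\rho<R$, tameness at scale $\rho$ will refer to $\mathcal G_{j(\rho)}$.

Put $\Lambda=\Lambda_R(0)$ and consider a $\Lambda$-admissible walk. A cell $(x,\rho)$ is *interior* if $\Lambda_\rho(x)\subset\Lambda$. Let $\mathcal C$ be the event that one of the following statements fails, in some instance whose relevant region lies in $\Lambda$.

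* The conclusion of Lemma 7, for each $x$ and each $j$ with $o\in\mathcal G_j^+$.
* The conclusion of Lemma 8 for $\mathcal G_{j(\rho)}$, for each cell $(x,\rho)$ with $s\le\rho<R$. We use $f=\psi((\cdot-x)/\rho)$ with $\Sigma=\{x\}$. We also use $f=\rho^{-d}\int_{B(x,i\rho)}\psi((\cdot-z)/\rho)\,dz$ with $\Sigma=\partial B(x,i\rho)$, for integers $1\le i\le L$.
* For each site $z\in B(0,6R)$, none of the first $R$ visits to $z$ is followed by $\sqrt R$ steps inside $B(z,s^3)$.

By Lemma 2, the mean exit time from $B(z,s^3)$ is at most $CR^{1/5}$ from any state. So the exit time has an exponential tail on that scale. A union bound gives $P(\mathcal C)\le\exp(-R^c)$.

Let $Y\subset\Lambda$ be a deterministic set of at most $M$ sites. It marks the places where spoiled cells will be tolerated. Let $\mathcal B_Y$ be the union of $\mathcal C$ and the event that some interior cell $(y,s)$ with $d_Y(y)>13Hs$ is spoiled. Put
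$$\Pi_n=\max_{i\le n}P(\mathcal B_Y\mid\mathcal F_i),\qquad\theta_j=R^{-50(j-j(s)+1)}.$$
If $\Pi_n<1$, then none of these failures has occurred by time $n$. Doob's inequality gives, for $\theta>0$,
$$\Pi_n\le\theta R^{-50}\quad\Longrightarrow\quad P\big(\sup_i\Pi_i>\theta\mid\mathcal F_n\big)\le R^{-50}.\tag{10}$$
For $Y=\varnothing$, hypothesis $\mathbf H(s)$ gives
$$\Pi_0\le|\Lambda|s^{-b}+P(\mathcal C)\le R^{-b_0}\le\theta_{j(R)}R^{-50}.\tag{11}$$

### Step 1. Light cells away from $Y$ are tame

Put $(h_\rho,K_\rho)=(14H,C_2)$ for $\rho=s$, and $(h_\rho,K_\rho)=(10,C_1)$ for $\rho>s$. We prove two statements for $s\le\rho<R$. They are asserted for all admissible walks, all $Y$, and all times $n$ with $\Pi_n\le\theta_{j(\rho)}$.

* **$(A_\rho)$** Every light interior cell $(x,\rho)$ with $d_Y(x)\ge h_\rho\rho$ is tame.
* **$(B_\rho)$** If $(x,L\rho)$ is interior and $N_n(x,L\rho)\le2\lambda_{L\rho}$, then every cell $(y,\rho)$ with $|y-x|\le HL\rho$ and $d_Y(y)\ge K_\rho\rho$ is light and tame.

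Statement $(A_s)$ holds because $\Pi_n<1$.

*$(A_\rho)$ implies $(B_\rho)$.* Suppose that $(y,\rho)$ is not light. We apply Lemma 10 in the coordinates $z\mapsto(z-x)/\rho$, with $h=h_\rho+1$ and with $x_0$ the image of $y$. We take $\mu$ to be the image of the occupation measure $\ell_n$, multiplied by $2/\lambda_\rho$.

Let $z$ correspond to a point of $\Omega$, so that $N_n(z,\rho)<\lambda_\rho/2$. Let $z'$ be a nearest lattice point. The cell $(z',\rho)$ is interior, and $d_Y(z')\ge h_\rho\rho$.

This cell is light at time $n$. Otherwise, consider the last time $n'$ at which it was light. It was tame then by $(A_\rho)$, so
$$N_{n'}(z,\rho)\ge\lambda_\rho-1-C\rho^{1+3\nu}>\lambda_\rho/2,$$
a contradiction. Hence $(z',\rho)$ is tame at time $n$.

The conditions of Lemma 8 therefore hold for $\Sigma=\{z'\}$. By covering, they also hold for every sphere $\partial B(y,i\rho)$ whose image lies in $\Omega$. Moving the centre of the test function from $z'$ to $z$ changes $\sum\Delta f(X_i)$ by $O(\rho^{-1+3\nu})$. After rescaling, both hypotheses of Lemma 10 hold with $\varepsilon_1=O(\rho^{-0.1\nu})$. We conclude that
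$$N_n(x,L\rho)\ge\ell_n(B(x,L\rho/2))\ge L^{9/4}\lambda_\rho/2>2\lambda_{L\rho},$$
a contradiction. So $(y,\rho)$ is light, and it is tame by $(A_\rho)$.

*$(B_\rho)$ implies $(A_{\bar\rho})$ for $\bar\rho=L\rho<R$.* Let $(x,\bar\rho)$ and $n$ be as in $(A_{\bar\rho})$. By $(B_\rho)$, all cells $(y,\rho)$ with $y\in B(x,9\bar\rho)$ are light and tame. Their tameness gives (T1) for radii up to $\rho$. Their lightness gives (T1) for radii in $[\rho,\bar\rho]$, by covering. If $j(\bar\rho)=j(\rho)$, then (T2) follows as well.

Suppose instead that $j(\rho)=j$ and $j(\bar\rho)=j+1$. Put $t=t_j$. Let $n'\le n$ be a time with $X_{n'}\in B(x,6\bar\rho)$. Since $T\le\bar\rho^2$, we have $N_i(x,\bar\rho)\le2\lambda_{\bar\rho}$ for all $i\le n'+T$, whatever the walk does after time $n'$.

By (10), with conditional probability at least $1-R^{-50}$ given $\mathcal F_{n'}$, we also have $\Pi_i\le\theta_j$ for all $i$. In that case $(B_\rho)$ keeps the states in $\mathcal G_j$ up to time $n'+T$, as long as the walk stays in $B(x,9\bar\rho)$. By Lemma 4(b) it does stay there, except with probability $\exp(-t^{\kappa/3})$. Therefore
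$$\beta_J(\omega_{n'})\le t^{-20}.$$

Apply this conclusion first to the walk with law $P_o$, with $Y=\varnothing$, $x=0$ and $n=0$. This is allowed by (11), and shows that $o\in\mathcal G_j^+$.

Now return to the given walk. The occupation bounds in Lemma 7 follow from (T1) at scale $\rho$, since $\rho^{3\nu}\le t^{60\kappa}$. By Lemma 7(i), all states up to time $n$ with position in $B(x,6\bar\rho)$ are sparse, and so lie in $\mathcal G_j^+$. By Lemma 7(ii), those with position in $B(x,4\bar\rho)$ lie in $\mathcal G_{j+1}$. This is (T2).

Both statements are proved. Part (ii) of Proposition 11 follows from $(A_\rho)$ with $Y=\varnothing$, together with (10) and (11).

### Step 2. Occupation times at scale $R$

Suppose $N_n(0,R)\le2\lambda_R$ and $\Pi_n\le\theta_{j(R)}$. We claim that
$$(y,\rho)\text{ is light and tame whenever }|y|\le10R,\ \ s\le\rho<R,\ \ d_Y(y)\ge C_2\rho.\tag{12}$$
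For each scale $\rho<\rho'<R$, choose a site $y_{\rho'}$ within $4MC_1\rho'$ of $y$ with $d_Y(y_{\rho'})\ge C_1\rho'$. One exists among any $M+1$ collinear sites spaced $3C_1\rho'$ apart. Put $y_R=0$ and $y_\rho=y$. Then $|y_{\rho'}-y_{\rho'/L}|\le H\rho'$, and all these cells are interior. Applying the statements $(B)$ from the top down proves (12).

We deduce (T1) for $(0,R)$. Let $|y|\le4R$ and $\sqrt R\le\rho'\le R$. To each site $z\in B(y,\rho')$ with $d_Y(z)>s^2$, assign the largest scale $\rho\le\min(\rho',R/L,d_Y(z)/C_2)$. The sites with a given scale $\rho$ are covered by a bounded number of balls of radius $\rho/2$ centred at such sites. By (12), summing over scales,
$$\ell_n\big(B(y,\rho')\cap\{d_Y>s^2\}\big)\le C\rho'^{\,2+2\nu}.$$

The same argument bounds the time spent in $B(0,6R)\cap\{s^2<d_Y\le s^2+1\}$ by $s^5$. Each sojourn in $\{d_Y\le s^2\}$ has diameter at most $3Ms^2$. It begins at time $0$ or just after a visit to that layer. As no failure in $\mathcal C$ has occurred, the sojourns meeting $B(0,5R)$ have total length at most $Cs^5\sqrt R\le R$. Since $C\rho'^{\,2+2\nu}+R\le R^{3\nu}\rho'^2$, (T1) holds.

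### Step 3. The good class at scale $R$

Put $Q=t_{j(R)}$. Let $t=t_{j_*}$ be the largest time scale not exceeding $Q^{1-\gamma}$. In Steps 3 and 4, the notation of Section 3 refers to $\mathcal G=\mathcal G_{j_*}$. This class has $\varepsilon\le t^{-1/20}$. So Lemma 4 applies for $k=Q/t\le Q^{2\gamma}$ blocks, and $kJ^2\varepsilon\le Q^{-1/30}$.

Let $Q_1$ be the least multiple of $t$ above $Q^{1-\gamma/3}$, and put
$$\rho_1=Q^{1/2-\gamma/7},\qquad\rho_2=Q^{1/2-\gamma/4},\qquad\rho_3=Q^{1/2-\gamma/3}.$$
Let $\mathcal T$ be the set of states $\omega=(A,x)$ that satisfy (G1) at time scale $Q$ and also
$$P_\omega\Big(\max_{i\le Q_1}|X_i-x|\le\rho_1,\ \text{ and }\ \omega_i\in\mathcal G\text{ for }Q_1\le i\le Q\Big)\ge1-Q^{-3\delta}.\tag{13}$$
We claim that $\mathcal T$ is $(Q,Q^{-\delta},ku)$-good. Its diffusivity is then that of $\mathcal G$.

Apply Lemma 4(a) from time $Q_1$. The law of $X_Q-x$ is within
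$$C\big(Q^{-3\delta}+kJ^2\varepsilon+\rho_1/\sqrt Q+Q_1/Q\big)\le CQ^{-3\delta}$$
of $p_{ku}$. This gives (G2). With (G1) it also gives $|E_\omega(X_Q-x)|\le CQ^{1/2+\kappa-3\delta}$, and hence (G3).

For (G4), let $\omega,\omega'\in\mathcal T$ have position $x$, and put $\mathcal D=\mathcal D(\omega,\omega')$. If $\operatorname{dist}(x,\mathcal D)>\rho_1$, let the walks take the same steps until time $Q_1$, as long as they stay in $B(x,\rho_1)$. Then use Lemma 4(c). This coupling fails with probability $O(Q^{-3\delta})$.

Otherwise, let $\Phi$ be a $[0,1]$-valued function of the position and of the patterns outside $\mathcal D^{+\xi(Q)}$. Apply Lemma 4(d) at time $Q_1$, with
$$A^0=A,\qquad m=\lceil Q^{1-\gamma/7}/t\rceil,\qquad\Gamma=\mathcal D^{+(2\rho_1+D_m)}.$$
Note that $\Gamma^{+r}\subset\mathcal D^{+\xi(Q)}$. Both means of $\Phi$ at time $Q$ are within $CQ^{-3\delta}$ of averages of the same function $p_{mu}*F$ over points of $B(x,\rho_1)$. This function varies on that ball by at most $C\rho_1/\sqrt{mt}\le CQ^{-\gamma/14}$. This proves (G4).

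### Step 4. The walk escapes from $Y$

Suppose that at time $n$ the cell $(0,R)$ is light, $|X_n|\le4R$, and $\Pi_n\le R^{-b_0}$. We show that $\omega_n\in\mathcal T$. Probabilities in this step are conditional on $\mathcal F_n$.

Let $\zeta$ be the first time at which $\Pi>\theta_{j(R)}$. By (10), $P(\zeta<\infty)\le R^{-50}$. Call a time $i\in[n,n+Q]$ *legal* if $i<\zeta$ and $|X_i|\le6R$. At legal times (12) applies. The least scale $\rho$ with $j(\rho)=j_*$ satisfies $C_2\rho\le\rho_3$. Hence
$$\omega_i\in\mathcal G\quad\text{at every legal time with }d_Y(X_i)\ge\rho_3.\tag{14}$$

*Displacement.* Let $l\le k$. To travel a distance $(M+1)(D_l+2\rho_3+4)$, the walk must cross an annulus around $X_n$ of width greater than $D_l+2$ on which $d_Y\ge\rho_3$. By (14) and Lemma 4(b), the probability that this happens within $lt$ steps and that $\zeta=\infty$ is at most $Q\exp(-t^{\kappa/3})$.

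Take $l=Q_1/t$ and $l=k$. Except with probability $2R^{-50}$, the walk moves at most $\rho_1$ in $Q_1$ steps, and at most $Q^{1/2+\kappa}\le R$ in $Q$ steps, and all times up to $n+Q$ are legal. In particular the walk stays in $\Lambda$, so these estimates transfer to $P_{\omega_n}$. This proves (G1).

To prove (13), it remains to show that $d_Y(X_i)\ge\rho_3$ throughout $[n+Q_1,n+Q]$, with probability $1-o(Q^{-3\delta})$. We may assume $Y\ne\varnothing$.

*A supermartingale.* Put $\gamma'=\gamma/10$ and
$$g(x)=\sum_{y\in Y}\max(1,|x-y|)^{-\gamma'}\le M.$$
Cut the path after time $n$ into *moves*, stopping at the first endpoint that is not legal. A move that starts at distance $D$ from $Y$ is of one of two kinds.

* If $D\ge s^2$, let $\rho$ be the largest scale not exceeding $\min(R/L,D/C_2)$. It is comparable to $D$. The move lasts $t'=t_{j(\rho)}$ steps. By (12) it starts from a state of $\mathcal G_{j(\rho)}$; let $J',\varepsilon'$ be the parameters of this class. We have $\Delta|x|^{-\gamma'}=-\gamma'(d-2-\gamma')|x|^{-2-\gamma'}$. So by (G1), (G2) and Taylor's formula, the mean change of $g$ is at most
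$$-ct'D^{-2-\gamma'}+C\big(t'^{3/2}D^{-3-\gamma'}+J'^2\varepsilon't'^{1/2+\kappa}D^{-1-\gamma'}+t'^{-10}\big)\le-c't'D^{-2-\gamma'}.$$
* If $D<s^2$, the move lasts until $d_Y\ge s^{5/2}$. Then $g$ decreases by at least $s^{-2\gamma'}/2$. The move stays in a ball of radius $s^3$, so its mean duration is at most $CR^{1/5}$ by Lemma 2.

Thus $g$ is a supermartingale along the endpoints of moves. While $D<\rho_2$, the mean duration of a move is at most $C\rho_2^{2+\gamma'}$ times the mean decrease of $g$. The time to reach an endpoint that is illegal or has $d_Y\ge\rho_2$ therefore has mean at most $C\rho_2^{2+\gamma'}$. It exceeds $Q_1$ with probability at most $CQ^{-\gamma/10}$.

From an endpoint with $d_Y\ge\rho_2$, the probability that a later endpoint has $d_Y\le4\rho_3$ is at most
$$M(4\rho_3/\rho_2)^{\gamma'}\le CQ^{-\gamma^2/120}.$$
By (G1), a move with $D\ge4\rho_3$ stays within $D/2$ of its start except with probability $Q^{-5}$. There are at most $Q+1$ moves. Since $3\delta<\gamma^2/120$, (13) follows.

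### Step 5. Choosing $Y$

Steps 2 and 4 show the following. The cell $(0,R)$ is not spoiled, for the class $\mathcal T$, provided that at each time $n$ some set $Y$ has $\Pi_n\le R^{-b_0}$. We now find such sets, using the supermartingale idea of [EK].

For an interior cell $(y,s)$, let $V_y(n)$ be the supremum of the probability that it is ever spoiled, over all $\Lambda_s(y)$-admissible continuations of $X_0,\dots,X_n$. Then $V_y(0)\le s^{-b}$ by $\mathbf H(s)$. Also, $V_y(n)$ bounds the actual conditional probability that the cell is spoiled. Directly from the definition:

* if $X_n\in\Lambda_s(y)$, then $E[V_y(n+1)\mid\mathcal F_n]\le V_y(n)$;
* if $X_n\notin\Lambda_s(y)$, then $V_y(n+1)\le V_y(n)$ surely.

*Flag* $y$ when $V_y$ first reaches $s^{-b/2}$, and stop $V_y$ at that time. Take $M+1$ centres at mutual distance greater than $13Hs$. Their regions $\Lambda_s(y)$ are disjoint, so the product of the stopped processes is a supermartingale. All of these centres are therefore flagged with probability at most $s^{-b(M+1)/2}$. The probability that some such family is flagged is at most $(|\Lambda|s^{-b/2})^{M+1}\le R^{-b-1}$.

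By Doob's inequality, $\sup_nP(\mathcal C\mid\mathcal F_n)\le R^{-b_0-1}$ except with probability $R^{-b-1}$.

Work outside these two exceptional events, and fix $n$. Let $Y$ be a maximal set of centres flagged by time $n$ with mutual distances greater than $13Hs$. Then $|Y|\le M$, and no centre with $d_Y>13Hs$ has been flagged. For this value of $Y$,
$$\Pi_n\le|\Lambda|s^{-b/2}+R^{-b_0-1}\le R^{-b_0}.$$
The earlier steps hold simultaneously for the finitely many deterministic sets $Y$, so they apply to this one. This proves $\mathbf H(R)$ and completes the proof of Proposition 11. ∎

## 7. Proof of Theorem 1

**Lemma 12.** *For every sufficiently large scale $s$, if $\varepsilon_0$ is small enough in terms of $s$, then $\mathbf H(s)$ holds with diffusivity $1$.*

*Proof.* Let $\mathcal G$ be the set of all states, and take $u=t$. From any state, the walk can be coupled to agree with $S$ for $n$ steps except with probability $C\varepsilon_0n$. This gives (G1)–(G3). For (G4), couple both walks to the same $S$. Condition (T2) is automatic.

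For (T1), fix a ball $B(y,\rho')$ as in that condition. There are constants $c,C'$ such that, from any point of this ball, $S$ does all of the following in its next $s^2$ steps with probability at least $2c$:

* it stays in $B(0,6s)$;
* it spends at least $s^2/2$ steps in $B(0,s/2)$;
* it visits $B(y,\rho')$ at most $C'\rho'^2$ times.

This follows from the invariance principle, and from the bound $C\rho'^2$ on the mean total time spent in the ball.

Start an *attempt* at each visit to $B(y,\rho')$ that is not part of an earlier attempt. End it after $s^2$ steps, or as soon as it has made more than $C'\rho'^2$ visits. Call it successful if the three properties hold. For small $\varepsilon_0$, each attempt succeeds with conditional probability at least $c$.

While $(0,s)$ is light, there are at most $2s^{2\nu}$ successes. A violation of (T1) needs at least $c's^{3\nu}$ completed attempts. So a violation while the cell is light has probability at most $\exp(-c''s^{3\nu})$. There are only polynomially many distinct lattice balls to consider. ∎

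Choose a large scale $s_0$, and then choose $\varepsilon_0$ by Lemma 12. Put $s_{i+1}=s_i^{20d}$. By Proposition 11, $\mathbf H(s_i)$ holds for all $i$. Since $\sum_is_i^{-\delta/3}<1/4$, the diffusivities of all the classes stay in $[3/4,5/4]$ and converge to a limit $\sigma^2$.

Let $n$ be large, and let $\rho$ be the least scale with $\rho^2\ge n^{1+\eta}$. Use the class given by Proposition 11(ii) at this scale, with $t=t_{j(\rho)}$. Then $\sqrt n\le t\le n^{1-\eta/2}$, and $k=\lceil n/t\rceil\le J^4$.

The cell $(0,\rho)$ is automatically light up to time $kt$, and $D_k\le\rho$. So Proposition 11(ii) and Lemma 4(b) give $\beta_k(o)\le1/n$. By Lemma 4(a) and (G1), there are $c>0$ and a coupling such that
$$P\Big(\max_{i\le n}\big|X_i-S_{\lfloor iu/t\rfloor}\big|>n^{1/2-c}\Big)\le n^{-c}.\tag{15}$$
As $u/t\to\sigma^2$, Donsker's theorem gives the invariance principle for $X$, with covariance $(\sigma^2/2d)I$.

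For $\theta\ge n^{-1/2}$, the probability that $S$ visits $B(0,\theta\sqrt n)$ after time $n/5$ is at most $C\theta^{d-2}$. Hence (15) gives
$$P\Big(\min_{n/2\le i\le n}|X_i|\le\sqrt n\,(\log n)^{-p}\Big)\le n^{-c}+C(\log n)^{-p(d-2)}.$$
When $p>1/(d-2)$ this is summable along powers of $2$. The Borel–Cantelli lemma gives the rate of escape for $X$.

Finally, $W_m=X_{\tau_m}$, where $\tau_m$ is the time of the $m$-th jump of $X$. We have $\tau_m\ge m$, and $\tau_m/m\to2$ almost surely. Both statements of Theorem 1 follow. ∎
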